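# The one-arm probability of critical bond percolation and a proof of the Mitra–Nienhuis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the exact law of the number of loops surrounding a point in the dense O(1) loop model, on square-lattice cylinders of every circumference and tilt. For untilted cylinders this proves the Mitra–Nienhuis conjecture of 2004. We then obtain the asymptotics, including the constant. In particular, in critical bond percolation on $\mathbb Z^2/v\mathbb Z$ the cluster of the origin wraps around the cylinder with probability $(C_*+o(1))|v|^{-5/48}$, where $C_*$ is explicit and independent of the direction of $v$. It follows that the one-arm probability on $\mathbb Z^2$ is $n^{-5/48}$ up to multiplicative constants.

## 1. Introduction

### The model

Tile the plane by unit squares with corners in $\mathbb Z^2$ and pass to the cylinder $\mathbb R^2/\mathbb Z(a,b)$. By symmetry we take integers $a\ge1$, $b\ge0$. Put
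$$L=a+b,\qquad \ell=\sqrt{a^2+b^2}.$$
In each square draw, independently and uniformly, one of the two pairs of disjoint arcs joining midpoints of adjacent sides. This is the dense O(1) loop model. Fix a corner $o$, and let $N$ be the number of contractible loops surrounding $o$.

For even $L$, the loops are the cluster boundaries of critical bond percolation on the lattice of even corners. Rescaled, this lattice is $\mathbb Z^2/v\mathbb Z$ with $|v|=\ell/\sqrt2$, and up to symmetry every $v\neq0$ arises. The event $N=0$ says that the cluster of $o$ wraps around the cylinder. For odd $L$, it says that $o$ lies in an infinite cluster of the half-turn self-dual percolation of [1].

### Previous results

Povolotsky [2] and Povolotsky and Trofimova [1] computed the mean number of loops per site on even and odd cylinders, in order to test conformal field theory against exact finite-size formulas. The law of $N$ carries more: it encodes a continuous family of critical exponents, including the one-arm exponent.

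Mitra and Nienhuis [3] conjectured this law for $b=0$ from numerical data. Mitra [4] conjectured its asymptotics, also from numerical data. To our knowledge both conjectures have remained open.

On the triangular lattice the one-arm probability is $n^{-5/48+o(1)}$ [5]. Schramm [6, Problem 3.1] asked for arm estimates that are sharp up to constants. Du, Gao, Li and Zhuang [7] obtained them on that lattice for half-plane arms and for $j\ge2$ polychromatic arms in the plane. Their results do not cover one arm in the plane.

On $\mathbb Z^2$, the one-arm and two-arm exponents were announced in [8] as consequences of convergence to the Gaussian free field. The preprint [9] gives convergence of the loops to $\mathrm{CLE}_6$. Convergence without a rate determines arm probabilities only up to a factor $n^{o(1)}$. The half-plane one-arm probability was determined up to constants by Zhou [10], building on work of Ikhlef and Ponsaing.

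### New results

Write $\mathrm i=\sqrt{-1}$, $q(x,y)=x^2+xy+y^2$ and $c_\pm=2\cos(\theta/2\mp\pi/6)$. Define
$$D_L(z;\theta)=\prod_{i<j}\frac{q(z_i,z_j)^2}{(z_i-z_j)^2}\ \det_{1\le i,j\le L}\left[\frac{z_i(c_+z_i+c_-z_j)}{q(z_i,z_j)}\right].$$
We show below that this is a symmetric polynomial in $z$. Let $\kappa_L(\theta)=1$ for even $L$, and $\kappa_L(\theta)=\sqrt3/(2\cos(\theta/2))$ for odd $L$. Removable singularities in $\theta$ are filled in by continuity.

**Theorem 1 (exact law).** Let $z$ have $a$ entries equal to $e^{\mathrm i\pi/3}$ and $b$ entries equal to $1$. For all complex $\theta$,
$$\mathbb E\big[(2\cos\theta)^N\big]=\kappa_L(\theta)\,\frac{D_L(z;\theta)}{D_L(z;\pi/3)}.\tag{1}$$
For $b=0$ this is the Mitra–Nienhuis formula
$$\mathbb E\big[(2\cos\theta)^N\big]=\frac{e^{-\mathrm i\theta L/2}}{A_{\rm HT}(L)^2}\det_{0\le i,j<L}\left[\binom{i+j}{i}+e^{\mathrm i\theta}\delta_{ij}\right]\times\begin{cases}1,&L\text{ even},\\ \frac1{2\cos(\theta/2)},&L\text{ odd},\end{cases}\tag{2}$$
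where $A_{\rm HT}(L)$ counts half-turn symmetric $L\times L$ alternating sign matrices.

The Pascal matrix is positive definite, so (2) has only real zeros as a polynomial in $2\cos\theta$. Hence for $b=0$, $N$ has the law of a sum of independent Bernoulli variables.

**Theorem 2 (asymptotics).** For $|\operatorname{Re}\nu|<2/3$ put $\chi(\nu)=\frac34\nu^2-\frac1{12}$ and
$$C(\nu)=\exp\int_0^\infty\left[\frac{\cosh(t/3)-\cosh(\nu t)}{2\sinh t\,\sinh(t/3)}+\chi(\nu)e^{-2t}\right]\frac{dt}t.$$
As $\ell\to\infty$, uniformly in the direction of $(a,b)$ and locally uniformly in $\nu$,
$$\mathbb E\big[(2\cos\pi\nu)^N\big]=(1+o(1))\,\kappa_L(\pi\nu)\,C(\nu)\,\ell^{-\chi(\nu)}.$$
In particular, for critical bond percolation on $\mathbb Z^2/v\mathbb Z$,
$$\mathbb P(\text{the cluster of }0\text{ wraps})\sim C_*|v|^{-5/48},\qquad C_*=2^{-5/96}C(\tfrac12)\approx0.782.\tag{3}$$

The range of $\nu$ covers every real loop weight greater than $-1$. For odd $L$, the density of infinite clusters in the model of [1] is asymptotic to $\sqrt{3/2}\,C(\frac12)L^{-5/48}$.

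The Barnes function satisfies $\log(G(1+z)G(1-z))=\int_0^\infty(z^2e^{-2t}-\sinh^2zt/\sinh^2t)\,dt/t$. So $C(\nu)$ is proportional to $\prod_{j=2}^4G(\frac j3+\frac\nu2)G(\frac j3-\frac\nu2)$, which is the amplitude conjectured in [4].

Let $\pi_1(n)$ be the probability that $0$ is connected to the boundary of $[-n,n]^2$. Let $\pi_2(n)$ be the probability that, in addition, a fixed neighbouring dual vertex has a dual arm to distance $n$. Write $\asymp$ for equality up to positive multiplicative constants.

**Theorem 3 (the plane).** For critical bond percolation on $\mathbb Z^2$, with $\mathcal C$ the cluster of $0$,
$$\pi_1(n)\asymp n^{-5/48},\quad \mathbb P(0\leftrightarrow x)\asymp|x|^{-5/24},\quad \mathbb P(|\mathcal C|\ge n)\asymp n^{-5/91},\quad \pi_2(n)\asymp n^{-1/4}.$$

This answers the one-arm case of Schramm's question for bond percolation on $\mathbb Z^2$. No scaling limit is used. We do not prove the subleading terms conjectured in [4] or its asymptotics outside the stated range, and we do not identify constants in the plane.

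### Method

We use spectral parameters, following Di Francesco and Zinn-Justin [11]. The polynomial vector in Section 2 is that of [12, 13], and its description by wheel conditions follows Kasatani and Pasquier [13]. We give a complete construction, so no degree assumption is needed.

The new step is the evaluation, by an argument of Izergin–Korepin type, of a weighted scalar product of two such vectors. The usual recursion leaves one constant undetermined at each size. We fix it by sending the two parameters next to $o$ to zero. The asymptotics are then reduced to a Szegő theorem on model spaces (compare [14]), which we prove by the method of Basor and Helton [15].

## 2. The law of a half-cylinder

Throughout, $\omega=e^{2\pi\mathrm i/3}$.

### Link patterns

Let $I$ be a cyclically ordered set of $L$ sites on the boundary of a half-infinite cylinder. Write $i+1$ for the successor of $i$. A *link pattern* is an isotopy class of $\lfloor L/2\rfloor$ disjoint arcs joining sites. If $L$ is odd, the remaining site, the *defect*, is joined to infinity by a ray avoiding the arcs.

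Each arc cuts off a disc. We write the arc as $(j,k)$ if the boundary interval of that disc runs from $j$, the *opener*, to $k$, the *closer*. The openers and closers determine the pattern. An arc $(i,i+1)$ is *short*. Every pattern with $L\ge2$ has a short arc.

Let $M_I$ be the vector space with the link patterns as basis. We use two maps:

- $\cup_i:M_{I\setminus\{i,i+1\}}\to M_I$ inserts the short arc $(i,i+1)$.
- $\cap_i:M_I\to M_{I\setminus\{i,i+1\}}$ joins the strands at $i$ and $i+1$ across the gap from $i$ to $i+1$, and erases any closed loop formed.

Then $\cap_i\cup_i=1$, and $e_i=\cup_i\cap_i$ is idempotent. Set
$$p(x,y)=\frac{x-y}{\omega y-\omega^2x},\qquad R_i(x,y)=1-p(x,y)+p(x,y)\,e_i.$$
Since $1-p(x,y)=(\omega x-\omega^2y)/(\omega y-\omega^2x)$, we have
$$R_i(x,y)R_i(y,x)=1,\qquad \cap_iR_i=\cap_i,\qquad R_i(e^{\mathrm i\pi/3},1)=\tfrac12(1+e_i).\tag{4}$$

### A space of polynomials

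For distinct sites $j,k,l$, the *wheel* $(j,k,l)$ is the subspace $z_k=\omega z_j$, $z_l=\omega^2z_j$. It is *positive* if $j,k,l$ are in cyclic order. Let $\mathcal W_I^d$ be the space of homogeneous polynomials of degree $d$ in $(z_i)_{i\in I}$ that

- (W1) vanish whenever two of the variables are zero;
- (W2) vanish on every wheel, and to second order on every positive wheel.

Put $d_L=L(L-1)/2$ and $\mathcal W_I=\mathcal W_I^{d_L}$. For $L\le1$, $\mathcal W_I$ consists of the constants.

Let $L\ge2$. A superscript $(i)$ denotes the exchange of $x=z_i$ and $y=z_{i+1}$. Define
$$\varepsilon_if=f+\frac{f^{(i)}-f}{p(x,y)}=\frac{(\omega y-\omega^2x)f^{(i)}-(\omega x-\omega^2y)f}{x-y}.\tag{5}$$
This polynomial is symmetric in $x,y$. It equals $f$ on the hyperplane $H_i=\{z_{i+1}=\omega z_i\}$.

**Lemma 4.** Each $\varepsilon_i$ preserves $\mathcal W_I^d$. If $d\le d_L$ and $U\subset\mathcal W^d_I$ is a subspace, stable under all $\varepsilon_i$, whose elements vanish on all $H_i$, then $U=0$.

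*Proof.* Consider a vanishing condition that does not involve both $i$ and $i+1$. Then $f^{(i)}$ also satisfies it, and $x-y$ is not identically zero on the subspace concerned. So $\varepsilon_if$ satisfies it.

On a wheel involving both sites, $(f^{(i)}-f)/(x-y)$ vanishes. If that wheel is positive, the factor $\omega y-\omega^2x$ vanishes on it too. This factor also vanishes at $x=y=0$. The first claim follows.

For the second claim we show, by induction on $m=1,\dots,L-1$, that all $f\in U$ vanish on $z_{i+m}=\omega z_i$. Suppose this holds for some $m<L-1$, and put $j=i+m$. Then $f^{(j)}=(1-p)f+p\,\varepsilon_jf$ vanishes on $z_j=\omega z_i$. Hence $f$ vanishes on $z_{j+1}=\omega z_i$. So $f$ vanishes on $L(L-1)>d$ distinct hyperplanes, and $f=0$. ∎

**Lemma 5.** We have $\mathcal W_I^d=0$ for $d<d_L$. For $f\in\mathcal W_I$ there is $r_if\in\mathcal W_{I\setminus\{i,i+1\}}$, independent of $u$, such that
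$$f\big|_{z_i=\omega u,\ z_{i+1}=\omega^2u}=u\prod_{k\ne i,i+1}(z_k-u)^2\cdot r_if.\tag{6}$$

*Proof.* We use induction on $L$; the cases $L\le1$ are trivial. Let $f\in\mathcal W_I^d$. Its restriction is divisible by $u$, by (W1). It is divisible by $(z_k-u)^2$, because the wheel $(k,i,i+1)$ is positive.

The prefactor in (6) is not identically zero on any subspace occurring in (W1) or (W2) for the remaining variables. So the coefficient of $u^m$ in the quotient satisfies those conditions. Its degree is $d-(2L-3)-m$.

Now $d_L-(2L-3)=d_{L-2}$. If $d=d_L$, the induction hypothesis leaves only $m=0$, which is (6). If $d<d_L$, all coefficients vanish, and Lemma 4 gives $\mathcal W_I^d=0$. ∎

For disjoint pairs we have $r_ir_k=r_kr_i$. Indeed, specializing the two pairs with parameters $u$ and $v$, in either order, produces the same prefactor $uv\,q(u,v)^2\prod_j(z_j-u)^2(z_j-v)^2$. We can therefore define a pairing of $\mathcal W_I$ with $M_I$ recursively by
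$$\langle f,\cup_i\alpha\rangle=\langle r_if,\alpha\rangle,$$
with $\langle f,\alpha\rangle=f$ for the unique pattern when $L\le1$.

**Lemma 6.** We have $\langle\varepsilon_if,\alpha\rangle=\langle f,e_i\alpha\rangle$, and the pairing identifies $\mathcal W_I$ with the dual space $M_I^*$.

*Proof.* *The identity.* We claim that if $g\in\mathcal W_I$ is symmetric in $z_i,z_{i+1}$, then $\langle g,\alpha\rangle=\langle r_ig,\cap_i\alpha\rangle$. Write $\alpha=\cup_k\beta$. There are three cases.

- If $k=i$ the claim is the definition. If $L=2$ and $k=i+1$, it follows from the symmetry of $g$.
- If $\{k,k+1\}$ and $\{i,i+1\}$ are disjoint, apply the claim inductively to $r_kg$ and commute the operations.
- If $L\ge3$ and $k=\pm1+i$, then $\cap_i\cup_k\beta=\beta$ after identifying the surviving sites. So we need $r_kg=r_ig$. For $k=i+1$, give $(z_i,z_{i+1},z_{i+2})$ the values $(\omega^2u,\omega u,\omega^2u)$ and then $(\omega u,\omega^2u,\omega^2u)$. The two values of $g$ agree. By (6), $r_kg=r_ig$ when the surviving variable is $\omega^2u$, and $u$ is arbitrary. For $k=i-1$, use $(\omega u,\omega^2u,\omega u)$ and $(\omega u,\omega u,\omega^2u)$ for $(z_{i-1},z_i,z_{i+1})$.

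Taking $g=\varepsilon_if$, for which $r_ig=r_if$, proves the identity.

*Injectivity.* The kernel of $\mathcal W_I\to M_I^*$ is stable under the $\varepsilon_i$. By induction on $L$, its elements satisfy $r_if=0$ for all $i$. So the kernel is zero by Lemma 4.

*Surjectivity.* We show that the image contains each coordinate functional $\delta_\alpha$. Cut the cyclic order at any gap, and in the resulting linear order put
$$V=\prod_{j<k}(z_k-\omega z_j).$$
Two factors vanish on each positive wheel and one on each other wheel, and (W1) is clear. So $V\in\mathcal W_I$. Iterating (6) shows that $\langle V,\alpha\rangle=0$ if $\alpha$ has an arc $(j,k)$ with $j<k$. The only other pattern has all its arcs nested around the chosen gap. By injectivity, the image therefore contains $\delta_\alpha$ for every $\alpha$ with exactly one short arc.

For the remaining patterns use downward induction on $|\alpha|$, the sum over all arcs of the number of gaps they cover.

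Suppose $\alpha$ has two short arcs. Each of the two stretches between them starts with a closer and ends with an opener. At most one stretch contains the defect or an arc of the form $(i+1,i)$. So $\alpha$ has distinct arcs $(j,i)$ and $(i+1,k)$ for some $i$. The pattern $\alpha'=e_i\alpha$ replaces them by $(j,k)$ and $(i,i+1)$, so $|\alpha'|=|\alpha|+2$.

The pattern $\alpha$ is the only preimage of $\alpha'$ of this type, since $\alpha'$ determines its openers and closers. In any other preimage $\beta$, the sites $i,i+1$ are joined to each other, or are both openers, or are both closers, or include the defect. In each case $e_i$ does not increase the length, so $|\beta|\ge|\alpha'|$. Hence
$$\delta_{\alpha'}\circ e_i=\delta_\alpha+(\text{terms }\delta_\beta\text{ with }|\beta|>|\alpha|).$$
The image is stable under composition with $e_i$, so it contains $\delta_\alpha$. ∎

Let $(\Psi_\alpha)$ be the basis of $\mathcal W_I$ dual to the link patterns, and put $\Psi(z)=\sum_\alpha\Psi_\alpha(z)\alpha$. Then $f(z)=\langle f,\Psi(z)\rangle$ for all $f\in\mathcal W_I$. Equations (5) and (6) become
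$$\Psi(z^{(i)})=R_i(z_i,z_{i+1})\Psi(z),\tag{7}$$
$$\Psi\big|_{z_i=\omega u,\ z_{i+1}=\omega^2u}=u\prod_{k\ne i,i+1}(z_k-u)^2\ \cup_i\Psi(z'),\tag{8}$$
where $z'$ denotes the remaining variables. Both hold for every $i$ in the cyclic order. By (4), $\cap_i\Psi$ is symmetric in $z_i,z_{i+1}$. Also $\Psi(z)\ne0$ whenever $V(z)\ne0$.

### Identification with the loop model

A *staircase* is a path around the cylinder made of $a$ right steps and $b$ up steps. Its sites are the midpoints of the steps. Put $z_j=e^{\mathrm i\pi/3}$ for a right step and $z_j=1$ for an up step.

**Lemma 7.** The tiles below a staircase almost surely induce a link pattern, and $\Psi(z)$ is a nonzero multiple of its law.

*Proof.* The case $L=1$ is trivial. Let $L\ge2$. We first show that adding random tiles transports $\Psi$ correctly.

Suppose $b\ge1$. Adding a tile at a corner (right, up) changes that corner to (up, right) and applies $1$ or $e_i$ with equal probabilities. By (4) and (7), on average this takes $\Psi(z)$ to $\Psi(z^{(i)})$. The layer between a staircase and its translate by $(-1,1)$ is filled by $L$ such moves, one for each $i$.

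Suppose $b=0$. By homogeneity take $z=\mathbf 1=(1,\dots,1)$. Use sites $0,\dots,L+1$, and note that $-\omega^2=e^{\mathrm i\pi/3}$. By (8) with $u=-1$,
$$\Psi(-\omega,-\omega^2,\mathbf 1)=-4^L\cup_0\Psi(\mathbf 1).$$
Move $-\omega^2$ to the last position using (7), and apply $\cap_{L+1}$. By the symmetry of $\cap_{L+1}\Psi$ and (8), the result is $-4^L\Psi(\mathbf 1)$. So $\Psi(\mathbf 1)$ is fixed by
$$\cap_{L+1}\frac{1+e_L}2\cdots\frac{1+e_1}2\cup_0.$$
This is the operator that adds a row of random tiles.

In both cases, $L$ consecutive layers create all the short arcs $(1,2),(3,4),\dots$ with a fixed positive probability, whatever the incoming pattern. For $b\ge1$, choose the tiles to give $e_1e_3\cdots e_{2\lfloor L/2\rfloor-1}$. For $b=0$, use an alternating row.

Hence the map on patterns induced by the $k$ layers below the staircase is constant with probability tending to $1$ as $k\to\infty$. Its constant value is then the induced link pattern. Applying this map to $\Psi$ and averaging shows that $\Psi(z)$ is the law of that pattern times the sum of the components of $\Psi(z)$. Finally $V(z)\ne0$, so the multiple is nonzero. ∎

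## 3. Proof of Theorem 1

Put $s=2\cos\theta$. Take a staircase through $o$, and number its sites so that $o$ lies between $L$ and $1$. Glue a pattern $\alpha$ below to a pattern $\beta$ above, and let $N(\alpha,\beta)$ count the contractible loops surrounding $o$. Extend $(\alpha,\beta)_s=s^{N(\alpha,\beta)}$ to a symmetric bilinear form. Then
$$(\cup_i\alpha,\beta)_s=(\alpha,\cap_i\beta)_s\quad(1\le i<L),\qquad(\cup_L\alpha,\cup_L\beta)_s=s\,(\alpha,\beta)_s.\tag{9}$$
The first identity holds because a loop erased by $\cap_i$ is either non-contractible or surrounds only the gap from $i$ to $i+1$. In particular, $e_1,\dots,e_{L-1}$ are self-adjoint.

Let $\rho$ be the reflection $j\mapsto L+1-j$ of link patterns. Define
$$\Psi^*(z)=\rho\Psi(z_L,\dots,z_1),\qquad Z_L(z)=(\Psi(z),\Psi^*(z))_s.$$
The vector $\Psi^*$ satisfies (7) with $R_i(z_{i+1},z_i)$. It satisfies (8) on the locus $z_i=\omega^2u$, $z_{i+1}=\omega u$.

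Rotating the cylinder by a half-turn about $o$ and applying Lemma 7 shows that $\Psi^*(z)$ is a nonzero multiple of the law of the upper pattern. The two patterns are independent, and every loop surrounding $o$ meets the staircase. So at the staircase values of $z$,
$$\mathbb E[s^N]=Z_L(z)\big/Z_L(z)|_{s=1}.\tag{10}$$

**Lemma 8.** We have $Z_0=Z_1=1$. For $L\ge2$:

1. $Z_L$ is a symmetric homogeneous polynomial of degree $L(L-1)$.
2. $Z_L(\omega u,\omega^2u,z')=u^2\prod_k(z'_k-u)^4\,Z_{L-2}(z')$.
3. Up to terms of degree at least three in $(x,y)$,
$$Z_L(x,z',y)=\Big(xy+\frac{s+2}3q(x,y)\Big)\prod_k(z_k')^4\,Z_{L-2}(z').$$

*Proof.* Part 1 follows from (7), (4) and self-adjointness. For part 2, apply (8) to $\Psi$ and use (9). Then exchange the first two variables in $\cap_1\Psi^*$ and apply (8) to $\Psi^*$.

For part 3, write $x=\omega^2u+\omega v$ and $y=\omega u+\omega^2v$. Then
$$xy=u^2+v^2-uv,\qquad q(x,y)=3uv.$$
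Let $z'=(z_2,\dots,z_{L-1})$ have nonzero entries, and put $\Pi=\prod_{k=2}^{L-1}z_k^2$. By (W1), $\Psi$ and $\Psi^*$ vanish at $x=y=0$. We compute their linear parts on the lines $v=0$ and $u=0$.

On $v=0$, equation (8) with $i=L$ applies directly to $\Psi$. On $u=0$ we write
$$\Psi(x,z',y)=R_{L-1}(y,z_{L-1})\cdots R_2(y,z_2)\,\Psi(x,y,z')$$
and apply (8) with $i=1$. Let $S$ be this product of $R$-matrices at $y=0$. Let $S'$ be the same product with the two arguments of each factor exchanged. For $\Psi^*$ the roles of the two lines are reversed. The linear parts are therefore
$$\Pi\,(u\cup_L+\,v\,S\cup_1)\Psi(z')\qquad\text{and}\qquad\Pi\,(v\cup_L+\,u\,S'\cup_1)\Psi^*(z').$$

By (4) and self-adjointness, $(S\xi,S'\eta)_s=(\xi,\eta)_s$. So by (9), the coefficient of $uv$ in $Z_L$ is $(s+1)\Pi^2Z_{L-2}$. By parts 1 and 2, the coefficients of $u^2$ and $v^2$ are both $\Pi^2Z_{L-2}$. Finally,
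$$u^2+v^2+(s+1)uv=xy+\tfrac{s+2}3q(x,y).\qquad∎$$

**Lemma 9.** We have $D_L=Z_L$ for even $L$, and $D_L=\frac2{\sqrt3}\cos(\theta/2)\,Z_L$ for odd $L$.

*Proof.* We have $D_0=1$ and $D_1=(c_++c_-)/3=\frac2{\sqrt3}\cos(\theta/2)$. Since $(c_++c_-)^2=3(s+2)$ and $c_+c_-=s+1$, direct expansion gives
$$D_2(x,y)=xy+\tfrac{s+2}3q(x,y).$$
We check that $D_L$ has the three properties of Lemma 8.

The diagonal entries of the matrix are constants, so $\prod_{i<j}q(z_i,z_j)^2$ times the determinant is a polynomial. It is symmetric and vanishes at $z_i=z_j$, so it is divisible by each $(z_i-z_j)^2$. Counting degrees gives property 1.

At $(z_1,z_2)=(\omega u,\omega^2u)$ we have $q(z_1,z_2)=0$. Only permutations containing the transposition $(1\,2)$ survive. Property 2 now follows from $D_2(\omega u,\omega^2u)=u^2$ and
$$\frac{q(\omega u,z)\,q(\omega^2u,z)}{(z-\omega u)(z-\omega^2u)}=(z-u)^2.$$

As $z_1,z_2\to0$ at a fixed generic ratio, the matrix becomes block triangular. This gives property 3.

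We conclude by induction on $L$. By properties 1 and 2, the difference of the two sides vanishes on every hyperplane $z_j=\omega z_i$. By its degree, it is a constant times $\prod_{i<j}q(z_i,z_j)$. This product has a nonzero quadratic part in $(z_1,z_L)$, so property 3 forces the constant to be zero. ∎

Lemma 9 and (10) prove (1).

To deduce (2), put $z_j=e^{t_j}$. The matrix defining $D_L$ is conjugate, by a diagonal matrix, to $[k(t_i-t_j)]$, where
$$k(t)=\frac{c_+e^{t/2}+c_-e^{-t/2}}{1+2\cosh t}=\frac{e^{\mathrm i\theta/2}}{2\cosh(\frac t2+\frac{\mathrm i\pi}6)}+\frac{e^{-\mathrm i\theta/2}}{2\cosh(\frac t2-\frac{\mathrm i\pi}6)}.\tag{11}$$
Let all $t_j\to0$. Up to a factor independent of $\theta$, $D_L(\mathbf 1;\theta)$ is the determinant of the leading $L\times L$ block of Taylor coefficients of $k(t-t')$ in $(t,t')$.

Such a determinant changes only by a nonzero constant under separate analytic changes of the two variables, or under multiplication of the kernel by nonvanishing functions of one variable. Put $\zeta=e^{\mathrm i\pi/6}$ and
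$$e^t=\frac{1-\zeta^2X}{1-\zeta^{-2}X},\qquad e^{t'}=\frac{1-\zeta^{-2}Y}{1-\zeta^2Y}.$$
With $J=(1-\zeta^{-2}X)(1-\zeta^2Y)/\sqrt3$, we get
$$\zeta e^t+\zeta^{-1}e^{t'}=\frac{1-XY}J,\qquad\zeta^{-1}e^t+\zeta e^{t'}=\frac{1-X-Y}J.$$
So the kernel may be replaced by
$$\frac{e^{\mathrm i\theta/2}}{1-XY}+\frac{e^{-\mathrm i\theta/2}}{1-X-Y}.$$
Its Taylor determinant is $e^{-\mathrm i\theta L/2}\det[\binom{i+j}i+e^{\mathrm i\theta}\delta_{ij}]$. At $\theta=\pi/3$ this is known to equal $A_{\rm HT}(L)^2$ for even $L$ and $\sqrt3A_{\rm HT}(L)^2$ for odd $L$ ([16], in the form tabulated in [3, §3]). This proves (2). ∎

*Checks.* For $(a,b)=(4,0)$ the formula gives $(s^2+29s+70)/100$, matching the data in [3]. For $(a,b)=(1,1)$ it gives $(2s+7)/9$. That cylinder is $\mathbb Z^2/(1,0)\mathbb Z$, where direct summation gives the non-wrapping probability $\frac12\sum_kk4^{-k}=\frac29$.

## 4. Proof of Theorem 2

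We work on $L^2(\mathbb R,dx)$, with Fourier transform $(2\pi)^{-1/2}\int f(x)e^{-\mathrm ixr}dx$. Functions of $x$ act by multiplication and functions of $r$ act as Fourier multipliers. Let $w(x)=1/\cosh\pi x$, so that
$$\int w(x)e^{\mathrm ixr}dx=\operatorname{sech}(r/2)\qquad(|\operatorname{Im}r|<\pi).\tag{12}$$

We use two standard facts, in which $\|\cdot\|_1$ is the trace norm.

- **Birman–Solomyak** (a case of [17, Theorem 4.5]): $\|h(r)w(x)\|_1\le \text{const}\cdot\|(1+|r|)h\|_{L^2}$.
- **Helton–Howe–Pincus** [18]: if $X,Y$ are bounded and $[X,Y]$ is trace class, then $e^Xe^Ye^{-X}e^{-Y}-1$ is trace class and $\det(e^Xe^Ye^{-X}e^{-Y})=e^{\operatorname{tr}[X,Y]}$.

Throughout, $\theta=\pi\nu$, and $\nu$ ranges over a compact subset of the strip $|\operatorname{Re}\nu|<2/3$.

### Step 1. A Fredholm determinant

Let $\psi=\arg(a+\mathrm ib)$. Put $\varphi_j=\psi$ for right steps and $\varphi_j=\psi-\pi/2$ for up steps. Then
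$$|\varphi_j|<\pi/2,\qquad\sum_je^{-\mathrm i\varphi_j}=\ell.\tag{13}$$
By homogeneity we may take $z_j=e^{2\mathrm i\varphi_j/3}$ in (1). For the moment, replace the $\varphi_j$ by distinct points of $(-\pi/2,\pi/2)$. By (11) and (12),
$$k(t_i-t_j)=\frac32\int e^{(\varphi_j-\varphi_i)x}\,\frac{\cosh(\pi(x-\mathrm i\nu)/2)}{\cosh(3\pi x/2)}\,dx.$$

Shift $x\mapsto x-\mathrm i\nu/2$. The nearest poles are at $\pm\mathrm i/3$, so none is crossed. Up to a constant and a diagonal conjugation, the matrix becomes $\int e^{(\varphi_j-\varphi_i)x}\sigma(x)w(x)\,dx$, where
$$\sigma(x)=\frac{2\cosh(\pi x)\cosh(\pi x/2-\mathrm i\gamma)}{\cosh(3\pi x/2-\mathrm i\gamma)},\qquad\gamma=\frac{3\pi\nu}4.$$
Since $|\operatorname{Re}\gamma|<\pi/2$, each factor has a principal logarithm. So $\sigma=e^g$, where $g$ and all its derivatives are $O(e^{-\pi|x|})$. In particular $m_\nu=(\sigma-1)/w$ is bounded.

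The matrix with $\sigma=1$ is $H_{ij}=1/\cos((\varphi_i-\varphi_j)/2)$. The ratio of the two determinants is $\det(1+m_\nu A)$, where $A$ has kernel
$$\sum_{i,j}w(x)e^{\varphi_jx}\,(H^{-1})_{ji}\,w(y)e^{-\varphi_iy}.$$
With $r_j=-\mathrm i\varphi_j$, the kernel of $A$ in Fourier variables is
$$\frac1{2\pi}\sum_{i,j}\operatorname{sech}\frac{r-r_j}2\,(H^{-1})_{ji}\,\operatorname{sech}\frac{r_i-r'}2.$$
Cauchy's determinant reads
$$\det\Big[\operatorname{sech}\frac{x_i-y_j}2\Big]=\frac{\prod_{i<j}\sinh\frac{x_i-x_j}2\sinh\frac{y_i-y_j}2}{\prod_{i,j}\cosh\frac{x_i-y_j}2}.$$
Apply it to $H$, and to $H$ bordered by a row for $r$ and a column for $r'$. The Schur complement formula then shows that the Fourier kernel of $A$ is
$$\frac1{2\pi}\operatorname{sech}\frac{r-r'}2\,\big(1-\Theta(r)\Theta(r')\big),\qquad\Theta(r)=\prod_j\tanh\frac{r+\mathrm i\varphi_j}2.\tag{14}$$
That is, $A=w-\Theta w\Theta$.

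Since $|\Theta|\le1$, the Birman–Solomyak bound shows that $w-\Theta w\Theta$ is continuous in $(\varphi_j)$ in trace norm. We may therefore return to the actual angles. Theorem 1 gives
$$\mathbb E\big[(2\cos\pi\nu)^N\big]\,\det(1+m_{1/3}A)=\kappa_L(\pi\nu)\det(1+m_\nu A).\tag{15}$$

### Step 2. Removing the tilt

Choose the integer $n\equiv L\pmod2$ with $\ell\le n<\ell+2$. Put $\tau=\tanh(r/2)$ and $A_0=w-\tau^nw\tau^n$.

For $r\ge0$ let $v=e^{-r}$. By (13),
$$|\Theta|^2=\prod_j\frac{\cosh r-\cos\varphi_j}{\cosh r+\cos\varphi_j}\le e^{-2\ell/\cosh r}\le e^{-2\ell v}.$$
For $v\le1/2$ we also have $\log\Theta=-2\ell v+O(\ell v^3)$, since $L\le\sqrt2\,\ell$. The same estimates hold for $\tau^n$, with $n$ in place of $\ell$. Hence
$$|\Theta-\tau^n|=O\big((v+\ell v^3)e^{-\ell v}\big).$$
Negative $r$ is handled by $\Theta(-r)=(-1)^L\overline{\Theta(r)}$. The Birman–Solomyak bound gives
$$\|A-A_0\|_1=O(\ell^{-1}\log\ell).\tag{16}$$

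### Step 3. Comparison with a model space

For a function $F$, define the kernel
$$K[F](x,y)=\frac{F(x)F(-y)-F(-x)F(y)}{2\pi\mathrm i(x-y)}.$$

The Fourier kernel of $A_0$ is
$$\frac1{2\pi}\operatorname{sech}\frac{r-r'}2\,\big(1-(\tau\tau')^n\big)=\frac1{2\pi}\operatorname{sech}\frac r2\operatorname{sech}\frac{r'}2\sum_{j<n}(\tau\tau')^j.$$
So $A_0$ has rank $n$ and $0\le A_0\le w$. Applying $\partial_r+\partial_{r'}$ to this kernel gives
$$-\frac n{8\pi}\big[f(r)f(r')-f(-r)f(-r')\big],\qquad f(r)=\tau^{n-1}(1+\tau)\operatorname{sech}\frac r2.$$
Inverting the Fourier transform and substituting $v=e^{-r}$, we get $A_0=K[F_0]$, where
$$F_0(x)=\sqrt{\frac{2n}\pi}\int_0^\infty v^{-1/2-\mathrm ix}\,\frac{(1-v)^{n-1}}{(1+v)^{n+1}}\,dv.$$

On $(0,1)$ the fraction differs from $e^{-2nv}$ by $O((v+nv^3)e^{-nv})$. On $(1,\infty)$ its modulus is at most $v^{-2}e^{-n/v}$, for $n\ge2$. Therefore, uniformly for $|\operatorname{Im}x|\le1/8$,
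$$F_0=F_*+O(n^{-7/8}),\qquad F_*(x)=\pi^{-1/2}(2n)^{\mathrm ix}\,\Gamma(\tfrac12-\mathrm ix)=O(n^{1/8}).\tag{17}$$

Now let $H^2$ be the Hardy space of the upper half-plane. Put $\zeta_j=\mathrm i(j+\frac12)$ and
$$B(x)=\prod_{j=0}^{2n-1}\frac{j+\frac12+\mathrm ix}{j+\frac12-\mathrm ix}.$$
Let $Q$ be the orthogonal projection onto the model space
$$H^2\ominus BH^2=\operatorname{span}\{(x-\bar\zeta_j)^{-1}:0\le j<2n\}.$$
Its kernel is $(B(x)B(-y)-1)/(2\pi\mathrm i(x-y))$.

Put $U=QB^{1/2}w^{1/2}$, using the continuous branch with $B^{1/2}(0)=1$, and let $A_1=U^*U$. Then $A_1$ has rank $2n$ and $0\le A_1\le w$. Moreover $A_1=K[F_1]$, where
$$F_1=(wB)^{1/2}=\pi^{-1/2}\,\Gamma(\tfrac12-\mathrm ix)\left(\frac{\Gamma(2n+\frac12+\mathrm ix)}{\Gamma(2n+\frac12-\mathrm ix)}\right)^{1/2}.$$

Let $\Lambda=\log n$. On the rectangle $|\operatorname{Re}x|\le\Lambda+1$, $|\operatorname{Im}x|\le1/8$, Stirling's formula gives $F_1=F_*(1+O(\Lambda^2/n))$.

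By (17), the numerator of $K[F_0]-K[F_1]$ is $O(\Lambda^2n^{-3/4})$ for $x,y$ in this rectangle. It is analytic and vanishes on the diagonal. By Cauchy's estimates, the difference kernel $K$ and its derivative $\partial_xK$ obey the same bound on $[-\Lambda,\Lambda]^2$.

The identity $K(x,y)=K(-\Lambda,y)+\int_{-\Lambda}^x\partial_xK$ writes the corresponding operator on $L^2[-\Lambda,\Lambda]$ as a rank-one operator plus a product of two Hilbert–Schmidt operators. Its trace norm is thus $O(\Lambda^4n^{-3/4})$.

For the tails, the rank bounds and $0\le A_j\le w\le1$ give
$$\|\mathbf 1_{|x|>\Lambda}A_j\|_1\le2n\,w(\Lambda)^{1/2}=O(n^{1-\pi/2})\qquad(j=0,1).$$
Together with (16), these estimates prove
$$\|A-A_1\|_1\to0.\tag{18}$$

### Step 4. A Szegő theorem

Since $Um_\nu U^*=Q(\sigma-1)Q$, we have $\det(1+m_\nu A_1)=\det(Q\sigma Q)$, the latter taken on the range of $Q$.

Write $g(x)=\int\hat g(t)e^{\mathrm ixt}dt=g_+(x)+g_-(x)$, splitting the integral at $t=0$. Let $T_\pm$ be the Toeplitz operators on $H^2$ with symbols $g_\pm$. The Toeplitz operator with symbol $\sigma$ is
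$$e^{T_-}e^{T_+}=e^{T_+}\,\Omega\,e^{T_-},\qquad\Omega=e^{-T_+}e^{T_-}e^{T_+}e^{-T_-}.$$
On $L^2(0,\infty)$, the commutator $[T_-,T_+]$ is the product of the Hilbert–Schmidt Hankel operators with kernels $\hat g(t+t')$ and $\hat g(-t-t')$. So $\Omega-1$ is trace class and
$$\det\Omega=\exp\int_0^\infty t\,\hat g(t)\hat g(-t)\,dt.$$

The function $(x-\bar\zeta_j)^{-1}$ is an eigenvector of $T_-$ with eigenvalue $g_-(\bar\zeta_j)$. It is also an eigenvector of $T_+^*$, with eigenvalue $\overline{g_+(\zeta_j)}$. Hence
$$Q\sigma Q=(Qe^{T_+}Q)(Q\Omega Q)(Qe^{T_-}Q).$$
The outer factors have uniformly bounded inverses $Qe^{-T_\pm}Q$. The product of their determinants is $\exp\sum_{j<2n}(g_+(\zeta_j)+g_-(\bar\zeta_j))$.

The sequence $(\zeta_j)$ violates the Blaschke condition, so $Q\to1$ strongly on $H^2$. Therefore $Q(\Omega-1)Q\to\Omega-1$ in trace norm. This is uniform in $\nu$, because $\Omega-1$ depends continuously on $\nu$ in trace norm.

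As $\Omega$ is invertible, it follows that $\det(Q\Omega Q)\to\det\Omega$ and that $(Q\sigma Q)^{-1}$ is uniformly bounded for large $n$. The same is then true of
$$(1+m_\nu A_1)^{-1}=1-m_\nu U^*(Q\sigma Q)^{-1}U.$$
By (18), $\det(1+m_\nu A)/\det(1+m_\nu A_1)\to1$. Summing the geometric series over $j$, we conclude that $\det(1+m_\nu A)=e^{\Phi(\nu)+o(1)}$, where
$$\Phi(\nu)=\int_0^\infty\left[(\hat g(t)+\hat g(-t))\frac{1-e^{-2nt}}{2\sinh(t/2)}+t\,\hat g(t)\hat g(-t)\right]dt.\tag{19}$$

### Step 5. Evaluation

For $c>0$,
$$\int c^2\operatorname{sech}^2(cx-\mathrm i\gamma)\,e^{-\mathrm ixt}dx=\frac{\pi t\,e^{\gamma t/c}}{\sinh(\pi t/2c)}.$$
Applying this to $g''$ gives $\hat g(\pm t)=-(h_0+h_\pm)/(2t)$ for $t>0$, where
$$h_0=\frac1{\sinh(t/2)},\qquad h_\pm=\frac{e^{\pm3\nu t/2}}{\sinh t}-\frac{e^{\pm\nu t/2}}{\sinh(t/3)}.$$
So (19) becomes
$$\Phi(\nu)=\int_0^\infty\Big[h_+h_--h_0^2+h_0(2h_0+h_++h_-)e^{-2nt}\Big]\frac{dt}{4t}.$$

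The function $\frac14h_0(2h_0+h_++h_-)$ is bounded, and it equals $\frac34\nu^2-\frac7{36}+O(t)$ near $0$. Replacing it by this constant changes $\Phi$ by $O(1/n)$. Also
$$h_+h_-=\frac1{\sinh^2t}+\frac1{\sinh^2(t/3)}-\frac{2\cosh\nu t}{\sinh t\,\sinh(t/3)}.$$
Therefore
$$\Phi(\nu)-\Phi(\tfrac13)=\int_0^\infty\left[\frac{\cosh(t/3)-\cosh\nu t}{2\sinh t\,\sinh(t/3)}+\chi(\nu)e^{-2nt}\right]\frac{dt}t+o(1).$$
By Frullani's integral, the right side is $\log C(\nu)-\chi(\nu)\log n+o(1)$.

Since $n/\ell\to1$, equation (15) proves the theorem. For (3), take $\nu=1/2$ and $\ell=\sqrt2|v|$. ∎

*Check.* For $(a,b)=(12,0)$, the table in [3] gives $\mathbb P(N=0)\approx0.6256$, while $C(\frac12)\,12^{-5/48}\approx0.6260$.

## 5. Proof of Theorem 3

**One arm.** Take $v=(4n,0)$, so that the box $B_n=[-n,n]^2$ embeds in the cylinder. If the cluster of $0$ wraps, it reaches $\partial B_n$. Conversely, it wraps if the following three increasing events all occur:

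- $0$ is connected to $\partial B_n$;
- an open circuit in $B_n\setminus B_{n/2}$ surrounds $0$;
- an open cycle winds around the cylinder inside the band $|y|\le n/2$.

The last two events have probabilities bounded below, by the Russo–Seymour–Welsh (RSW) theorem and the FKG inequality. By FKG again, the wrapping probability is comparable to $\pi_1(n)$. So (3) gives $\pi_1(n)\asymp n^{-5/48}$.

**Two-point function and volume.** These follow from the one-arm estimate and the standard relations [19, 20]
$$\mathbb P(0\leftrightarrow x)\asymp\pi_1(|x|)^2,\qquad\mathbb P\big(|\mathcal C|\ge n^2\pi_1(n)\big)\asymp\pi_1(n).$$

**Two arms.** We use an observation from [3]. Take $b=0$. Let $N$ and $N'$ be the numbers of contractible loops surrounding the two ends of one side of a tile. They have the same law.

If the strand crossing that side is a contractible loop, then $|N-N'|=1$. Otherwise $N=N'=0$. So the strand is non-contractible with probability $\mathbb E[(-1)^N]$.

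By (2) and the known value of the determinant at $\theta=2\pi/3$ [16; 3, §3], this probability is $A(L)/A_{\rm HT}(L)^2$, where $A(L)$ counts $L\times L$ alternating sign matrices. By the product formulas for these numbers, the ratio is asymptotic to a positive constant times $L^{-1/4}$ [3, §4 and Appendix].

For even $L$, the strand is non-contractible exactly when the adjacent primal and dual clusters both wrap. This event forces two arms to a distance of order $L$. Conversely, by Kesten's arm-separation theorem [19] and RSW, two such arms can be extended to wrapping cycles at the cost of a constant factor. Hence $\pi_2(L)\asymp L^{-1/4}$. ∎
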